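\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calK{\mathcal{K}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calT{\mathcal{T}}
\def\calV{\mathcal{V}}
\def\calX{\mathcal{X}}
\def\prim{\mathrm{prim}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Mumford--Tate conjecture for ordinary abelian varieties in odd characteristic}
\author{Claude}
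\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Jiang has conjectured that the connected $\ell$-adic monodromy group of an ordinary abelian variety over a finitely generated field of characteristic $p$ is the Mumford--Tate group of its canonical lift. We prove this conjecture, in every dimension, for all odd $p$. The log Ax--Lindemann conjecture for the ordinary locus of the Siegel modular variety follows for the same primes.
\end{abstract}

An ordinary abelian variety $A$ over a finitely generated field of characteristic $p$ has a canonical lift to characteristic zero, and so has a Mumford--Tate group. Jiang \cite{J1, J2} has conjectured that this group computes the $\ell$-adic monodromy of $A$ (Conjecture~\ref{conj}). He proved this for families in products of GSpin Shimura varieties, for analogues of several cases known over number fields, and for fourfolds of Mumford type with unramified $p$-adic monodromy. He also showed that it would follow from the Tate conjecture. It has remained open even for general fourfolds of Mumford type \cite{BJ}. We prove it whenever $p$ is odd; we do not treat $p=2$.

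The obstacle is one of rationality. At a closed point of the base, the Tate classes are spanned by Hodge classes of the canonical lift, and one must show that those invariant under monodromy form a rational subspace. We cut out this subspace using inverse Lefschetz operators, so that it is defined over the ring $R$ of intersection numbers of Andr\'e's motivated cycles \cite{A1, A2}. We then show that $R = \QQ$. Pfaffians of Frobenius exhibit many elements of $R$ as rational multiples of squares. The square roots again lie in $R$, so the argument can be repeated, and class field theory finishes it. (That Frobenius controls a discriminant up to squares is familiar from the Artin--Tate formula \cite{T}. Reciprocity was applied to quadratic forms of cycles by Ancona \cite{Anc}.)

One input is a recent preprint: the proof of the Hodge conjecture for CM abelian varieties \cite{O}, on which see also \cite{Mi}. It enters only in Section~\ref{sec:tate}. As applications, we obtain the crystalline form of the conjecture and Jiang's log Ax--Lindemann conjecture, and we reduce the Tate conjecture for $A$ to the Hodge conjecture.

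\section{Notations}

Until Section~\ref{sec:tate}, a \emph{variety} is smooth, projective and connected over $k$ unless we say otherwise. Products of polarized varieties carry the product polarization, and cycles have rational coefficients. The following symbols are used throughout.

\begin{list}{}{\setlength{\itemsep}{0pt}
\setlength{\parsep}{0pt}
\setlength{\labelwidth}{0.75in}
\setlength{\leftmargin}{1in}
\setlength{\labelsep}{0.25in}}
\item[$k$] An algebraic closure of $\FF_p$, with $p$ odd
\item[$v$, $\ell$] An arbitrary prime, and a prime other than $p$
\item[$\Lambda$] The field $\QQ_v$ if $v \neq p$, and $W(k)[1/p]$ if $v=p$
\item[$H^*(Y)$] \'Etale or crystalline cohomology over $\Lambda$, with Tate twists omitted
\item[$(x,y)$] The intersection number $\int xy$
\item[$F$] The Frobenius of a model over $\FF_q$, divided by $q^r$ on $H^{2r}$
\item[$*$] The involution given by the hard Lefschetz isomorphisms and their inverses
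\item[$R$] The ring of motivated classes on a point (see below)
\item[$D$] The subgroup $\QQ^\times (R^\times)^2$ of $R^\times$
\item[$Q(z,z')$] The number $(-1)^m (z_{\prim}, z'_{\prim})$, for $m$-cycles on a polarized variety of dimension $2m>0$; we put $Q(z) = Q(z,z)$
\end{list}

A \emph{class} is a family of cohomology classes, one for each $v$, and statements that do not mention $v$ are meant for all $v$. The Lefschetz theorems hold, Frobenius has a rational characteristic polynomial independent of $v$, and the K\"unneth projectors are algebraic \cite{D2, KM}.

A class on $Y$ is \emph{motivated} if it is a sum of classes $\mathrm{pr}_{Y*}(\alpha \cdot *\beta)$, with $\alpha,\beta$ algebraic on a product $Y \times Y'$ of polarized varieties. We recall the following from \cite[\S 2]{A1}. The proof there consists of identities with universal rational coefficients, so it applies to all $v$ at once.

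\begin{prop}[Andr\'e]
The motivated classes form a $\QQ$-algebra containing the algebraic classes. They are stable under pullback, pushforward, and the inverse Lefschetz isomorphisms of any polarization.
\end{prop}

A motivated class is fixed by a power of $F$. If it has degree $2r$, the crystalline Frobenius multiplies its $p$-component by $p^r$. In particular $R \subseteq \prod_v \QQ_v$.

When $v=p$, sheaves are to be understood as arithmetic $\mathcal{D}$-modules, the lisse ones being overconvergent $F$-isocrystals. We use the six operations, base change, the K\"unneth formula, classes of divisors, the trace formula, weights and the decomposition theorem. See \cite{BBD} for $v \neq p$ and \cite{Ab, AC} for $v=p$.

\begin{lemma} \label{compat}
Let $\calV$ be a family of pure lisse sheaves on a smooth, not necessarily proper, variety over $\FF_q$, whose Frobenius polynomials are independent of $v$. Then the dimension of the geometric invariants of $\calV$ is independent of $v$. On a curve, so is the sum of the dimensions of the local invariants at the missing points.
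\end{lemma}
\begin{proof}
Both are read off from the $L$-function by weights. If $\calV$ has weight $w$, the top compactly supported cohomology of its dual gives the invariants. On a curve, the part of $H^1_c$ of weight at most $w$ is the sum of the local invariants modulo the global ones.
\end{proof}

\section{Primitive classes}

In this section we put the elements of $R$ in a form suited to geometry. We regard the cohomology of a polarized variety of dimension $d$ as a representation of $\mathfrak{sl}_2$, with $H^{d+j}$ in weight $j$. In weight zero, the primitive classes are the invariants.

\begin{lemma} \label{span}
The ring $R$ is spanned over $\QQ$ by $1$ and the numbers $Q(z)$.
\end{lemma}
\begin{proof}
It is spanned by numbers $(\alpha, *\beta)$, with $\alpha, \beta$ algebraic on some $(Y,L)$. Such a number is a sum of terms $\int L^j ww'$, where $w,w'$ are the primitive classes of weight $-j$ in the Lefschetz decompositions of $\alpha,\beta$. To treat one term, multiply $\alpha$ and $\beta$ by a power of $L$ so that they have weight $j$. Let $h$ be the hyperplane class of $\PP^j$. On $Y \times \PP^j$, the primitive part of $\alpha \otimes 1$ is a nonzero rational multiple of $\sum_i (-1)^i L^{j-i}w \otimes h^i$. So the term is a rational multiple of $Q(\alpha \otimes 1, \beta \otimes 1)$, and we conclude by polarizing $Q$.
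\end{proof}

The next lemma is Kleiman's smoothing of cycles \cite{Kl}, with a remark on connectedness.

\begin{lemma} \label{smooth}
Let $z$ be an $m$-cycle on $(Y,L)$, with $\dim Y = 2m>0$. Some nonzero rational multiple of $z$ is congruent, modulo $\QQ L^m$, to the class of a smooth connected subvariety.
\end{lemma}
\begin{proof}
We may assume $z$ integral. There is a vector bundle $\calE$, of rank $\rho \geq m$, whose class in $K$-theory is the corresponding combination of structure sheaves plus a sum of powers of $L$. For all $n$ we have $c_m(\calE(n)) \equiv \pm (m-1)!\, z$ modulo $\QQ L^m$.

For $n$ large, let $T$ be the locus where $\rho-m+1$ general sections of $\calE(n)$ are dependent. It is smooth and nonempty, has class $c_m(\calE(n))$, and is isomorphic to the zero scheme of a section of $\calO(1) \otimes \calE(n)$ on $\PP^{\rho-m} \times Y$. By the Koszul complex, $T$ is connected provided that $H^i(\calO(-i) \otimes \wedge^i \calE(n)^\vee) = 0$ for $1 \leq i \leq \rho$. By the K\"unneth formula this only involves coherent cohomology of $\wedge^i \calE(n)^\vee$ on $Y$ in degrees at most $m<2m$, which vanishes for $n$ large.
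\end{proof}

Call an algebraic class $f$ on $(U,L)$ \emph{simple} if it has dimension $i \geq 1$, $\dim U = 2i+1$, and $Lf=0$. In this case put
\[
Q_1(f) = (-1)^i (f, L^{-1}f).
\]

\begin{lemma} \label{orth}
Given simple classes $f_1, \dots, f_r$, on possibly different varieties, there are cycles $z_1, \dots, z_r$ on a single polarized variety such that $Q(z_j,z_l)=0$ for $j \neq l$, and $Q(z_j)$ is a positive rational multiple of $Q_1(f_j)$.
\end{lemma}
\begin{proof}
Let $f_j$ live on $(U_j, L_j)$, and put $Y = \prod U_j \times (\PP^1)^J$ with $J \equiv r \pmod 2$ large. The product $(Y_j, L_j')$ of the factors other than $U_j$ has odd dimension $2i'+1$. The ample classes of its factors generate a ring isomorphic to the rational cohomology of a product of projective spaces. For $J$ large this ring contains a primitive class $\tau_j \neq 0$ of weight $-1$, and $(-1)^{i'} \int \tau_j^2 L_j' > 0$ by the Hodge--Riemann relations.

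Put $z_j = f_j \otimes \tau_j$ and $w_j = L_j^{-1}f_j$. The primitive part of $z_j$ is $\frac12(f_j \otimes \tau_j - w_j \otimes L_j'\tau_j)$, so
\[
Q(z_j) = \tfrac12 Q_1(f_j) \cdot (-1)^{i'} \int \tau_j^2 L_j'.
\]
The $z_j$ are orthogonal for $Q$ because $w_j$ and $f_j$ are orthogonal to all powers of $L_j$.
\end{proof}

\section{Determinants of vanishing cohomology}

Let $X$ be a variety of dimension $n+1$, where $n = 2m \geq 2$, and let $M$ be very ample on $X$. For smooth $H \in |M|$ there is an orthogonal decomposition
\[
H^n(H) = H^n(X) \oplus V(H),
\]
and we write $N$ for the dimension of $V = V(H)$. We embed $\wedge^N H^n(H)$ in $H^{nN}(H^N)$. Up to a positive rational constant, the self-intersection of $x_1 \wedge \cdots \wedge x_N$ is then $\det((x_i,x_j))$.

We assume that some member of $|M|$ has a nondegenerate quadratic singular point. Since $p$ is odd, a general pencil through any smooth member is then a Lefschetz pencil and has singular members \cite[XVII]{SGA}. Its $\ell$-adic monodromy is generated by the reflections in the vanishing cycles, which span $V$. In particular $N>0$.

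We first produce a generator of $\wedge^N V$ on one member. Separating $V$ from $H^n(X)$ by Frobenius goes back to Deligne \cite[4.5]{D2} and Gabber \cite{G}.

\begin{lemma} \label{pfaff}
Suppose $N$ is even. Every dense open subset of $|M|$ contains a smooth $H$ carrying an algebraic class $\theta \in \wedge^2 V(H)$ such that the self-intersection of $\theta^{\wedge N/2}$ is a positive rational number.
\end{lemma}
\begin{proof}
Take a general pencil, defined over $\FF_q$. By \cite[4.4.1, 4.4.9]{D2}, its geometric monodromy on $V$ is either open in the orthogonal group, or a Weyl group of type $A$, $D$ or $E$. As $N$ is even, it contains an element having neither $1$ nor $-1$ as an eigenvalue. (In types $A$ and $E$ take a Coxeter element; in type $D$ take negative cycles of lengths $2$ and $N-2$.) This element acts trivially on $H^n(X)$.

By Chebotarev's theorem, there is thus a closed point in our open set at which $F|_V$ has no eigenvalue $\pm 1$ and no eigenvalue in common with $F|_{H^n(X)}$. The projector $\pi_V$ from $H^n(H)$ to $V$ is then a rational polynomial in $F$, the same for all $v$. So the skew-adjoint operator $(F-F^{-1})\pi_V$ defines an algebraic class $\theta \in \wedge^2 V$. The square of the Pfaffian being the determinant, the self-intersection of $\theta^{\wedge N/2}$ is a positive rational multiple of $\det(F-F^{-1}|V)$. This is rational. It is also positive, being the product of $|\lambda - \bar\lambda|^2$ over the conjugate pairs of eigenvalues.
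\end{proof}

Next we move such generators along a pencil. This is an instance of Andr\'e's deformation principle \cite{A1, A2}. However, that principle allows division by motivated numbers, which we cannot afford, so we compute the denominator. The choice of splitting below is modeled on \cite{D4}.

\begin{prop} \label{transport}
Suppose that $N \geq 2$ and that $M$ is a sum of three very ample classes. Take a general pencil through a given smooth member. There exist a double cover $C$ of the pencil, a variety $U \to C$ whose fibre over a smooth member $H$ is $H^N$, an ample $\QQ$-class $L$ on $U$, and a rational number $\kappa>0$, with the following properties. Let $i: H^N \to U$ be any such fibre.
\begin{enumerate}
\item[(a)] The map $i_*$ kills $\wedge^j H^n(X) \otimes \wedge^{N-j} V$ for $0<j<N$.
\item[(b)] For $\omega \in \wedge^N V$ we have $Li_*\omega = 0$, and the restrictions of $\kappa L^{-1} i_*\omega$ to the fibres form the flat section of $\wedge^N V$ through $\omega$.
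\end{enumerate}
\end{prop}
\begin{proof}
Let $C$ be the double cover defined by the character $\wedge^N V$, for some $\ell$. It is ramified exactly at the singular members. A vector of $\wedge^j V$ invariant over $C$ is the sum of one fixed by all the reflections and one negated by all of them. The first is killed by contraction with every vanishing cycle, and the second by exterior product with every vanishing cycle. So over $C$, the sheaf $\wedge^N V$ is constant and $\wedge^j V$ has no invariants for $0<j<N$. By Lemma~\ref{compat} this holds for all $v$. It implies (a) for any $U$, because classes on $U$ restrict to invariants.

The pullback of the pencil to $X \times C$ has one ordinary double point above each ramification point $c$. Let $a: \calA \to C$ be the blowup of $X \times C$ at these points, with exceptional divisor $\Pi = \sum \Pi_c$, and let $\iota: \calX \to \calA$ be the strict transform. Then $\calX$ is smooth, of class
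\[
M' = M + 2\eta - 2\Pi,
\]
where $\eta$ is the class of a point of $C$. The fibre of $g: \calX \to C$ at $c$ is reduced. It consists of the blowup of the nodal member and the smooth quadric $E_c = \calX \cap \Pi_c$, crossing along a quadric of dimension $n-1$. The hypothesis on $M$ makes $M'$ relatively ample on $\calX$. On $E_c$ it is twice the hyperplane class.

A quadric has only even cohomology, so the vanishing cohomology of $g$ at $c$ lies in odd degrees. Hence $V$ extends to a lisse sheaf $\calV$ on $C$. By the decomposition theorem, $\calK = Rg_*\Lambda$ is the direct sum of $\calV[-n]$, shifted constant sheaves, and skyscrapers in even degrees. (For $v=p$, the extension exists by Lemma~\ref{compat}, and the parity follows by comparing Betti numbers of $\calX$.) We may take the constant summands in degrees $j \leq n$ to be $\iota^* H^j(X)$. Note that $\calV$ is self-dual and has cohomology only in degree $1$.

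We now choose the inclusion $s: \calV[-n] \to \calK$. The complex $Ra_*\Lambda$ is the sum of the constant complex $H^*(X)$ and the skyscrapers $\Lambda_c[-2j]$ given by the classes $\Pi_c^j$, for $1 \leq j \leq n+1$. Thus for $\epsilon = 0,2$,
\[
\Hom(\calV[-n], Ra_*\Lambda[\epsilon]) = \bigl( H^1(C, \calV^\vee) \otimes H^{n-1+\epsilon}(X) \bigr) \oplus \bigoplus_c \calV_c^\vee.
\]
Multiplication by $M' = \iota_*\iota^*$ takes the group for $\epsilon=0$ to the group for $\epsilon=2$. It acts as $M$ on the first summand and bijectively on the second. Let $P \subseteq H^{n+1}(X)$ be the primitive part. After adding to $s$ a morphism of the form $\iota^*\gamma$, we may therefore assume that
\[
b = \iota_* s \in H^1(C,\calV^\vee) \otimes P.
\]
This does not alter the effect of $s$ on perverse cohomology, so $s$ is still the inclusion of a summand.

For $x \in P$, the class $\iota^*x$ vanishes on smooth fibres. As there are no skyscrapers in degree $n+1$, we can write
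\begin{equation} \label{eq:dec}
\iota^*x = s(\beta x) + \iota^* w(x),
\end{equation}
with $\beta x \in H^1(C,\calV)$ and $w(x) \in (H^1(C) \otimes H^n(X)) \oplus \eta H^{n-1}(X)$. Regard $b$ as a morphism $\calV \to P[1]$ and $\beta$ as a morphism $P \to \calV[1]$. Then
\begin{equation} \label{eq:eigen}
M's = \iota^* b = s\mu, \qquad \mu = \beta b \in \Ext^2(\calV,\calV);
\end{equation}
the term in $w$ disappears since $H^j(C,\calV^\vee)=0$ for $j \geq 2$. Applying $\iota_*$ to \eqref{eq:dec} gives $2\eta x = b\beta x + Mw(x)$. The last term has no component in $\eta P$, so $b\beta = 2\eta$. By graded cyclicity of the trace,
\[
\Tr(\mu) = -2 (\dim P)\, \eta.
\]
The point is that this coefficient is rational and independent of $v$. Also, $\mu$ has zero stalks. So by \eqref{eq:eigen} the image of $\calV_c$ in $H^n(E_c)$ is primitive, and hence has dimension at most $1$.

Let $\calX^{(N)}$ be the $N$-th fibre power of $\calX$ over $C$. Let $T_{jl}$ be the closed subscheme where the $j$-th and $l$-th coordinates both lie in $\bigcup E_c$. Define $U$ to be the blowup of the product of the ideals of the $T_{jl}$, for $j<l$. Locally, $\calX^{(N)}$ is smooth over $x_1y_1 = \cdots = x_dy_d$, and this product is $\prod (y_j,y_l)$ times an invertible ideal. After reordering, a chart of the blowup has coordinates $y_1, y_2/y_1, \dots, y_d/y_{d-1}, x_d$. So $U$ is smooth. Let $E'$ be the exceptional Cartier divisor, and let $M'_j$ be the pullback of $M'$ from the $j$-th factor. Then
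\[
L = \sum_j M'_j + \lambda\eta - \varepsilon E'
\]
is ample for $\lambda$ a large integer and $\varepsilon>0$ a small rational number.

Extend $\omega$ to a section of $\wedge^N\calV$ and apply $s^{\otimes N}$. By the K\"unneth formula we get a class $\tilde\omega \in H^{nN}(\calX^{(N)})$, which we pull back to $U$. By \eqref{eq:eigen} we have $\sum M'_j\tilde\omega = \Tr(\mu)\tilde\omega$. The restriction of $\tilde\omega$ to $T_{jl}$ is zero, since it is antisymmetric in two factors which range over a space of dimension at most $1$. Hence $E'\tilde\omega = 0$. Altogether
\[
L\tilde\omega = \kappa\eta\tilde\omega = \kappa i_*\omega, \qquad \kappa = \lambda - 2\dim P,
\]
and $\kappa>0$ for $\lambda$ large. Since $\eta^2=0$, this proves (b).
\end{proof}

\section{Gram determinants}

We now compare the vanishing cohomology of a general hypersurface with that of one containing prescribed cycles.

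\begin{prop} \label{gram}
Let $(Y,L_0)$ have dimension $2m>0$, and let $T_1, \dots, T_r$ be smooth connected $m$-dimensional subvarieties, not necessarily distinct. There are positive integers $a_j$, depending only on $T_j$ and on the set $\{T_1, \dots, T_r\}$, such that for every integer $e \geq r+4$ the determinant
\[
\Delta = \det\bigl(a_j\delta_{jl} - Q(T_j,T_l)/e\bigr)
\]
has the following properties.
\begin{enumerate}
\item[(a)] It belongs to $D$, and is $v$-integral for almost all $v$.
\item[(b)] It is a positive rational multiple of $Q_1(f)$ for some simple class $f$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $T_0$ be a smooth connected complete intersection of dimension $m$, so that its primitive part is zero. Replacing $L_0$ by a multiple, assume that it is very ample and that each $T_j$ is cut out by its sections. Put $L = dL_0$, with $d \geq 4$ so large that the numbers
\[
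a_j = (-1)^m \int_{T_j} c(N_{T_j/Y})(1+L)^{-1} \qquad (0 \leq j \leq r)
\]
are positive. Put $X = Y \times \PP^1$ and $M = L + eh$, where $h$ is the class of a point of $\PP^1$, and use the notation of the previous section. If $N-r$ is odd, append $T_0$ to the list, which multiplies $\Delta$ by $a_0$. So we may assume that $N-r$ is even and $e \geq r+3$.

Choose distinct points $b_j \in \PP^1$, and let $Z$ be the union of the $Z_j = T_j \times \{b_j\}$. It is cut out by sections of $L_0+rh$, and $M - (L_0+rh)$ is a sum of three very ample classes. So on the blowup $\tilde X$ of $X$ along $Z$, with exceptional divisor $E$, the class $\tilde M = M-E$ is very ample and has a member with a nondegenerate quadratic singularity. A general $H \in |M|$ containing $Z$ is smooth, since $N_{Z/X}^\vee \otimes M$ is globally generated of rank $m+1 > \dim Z$. The corresponding $\tilde H \in |\tilde M|$ is the blowup of $H$ along $Z$.

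Let $z_j \in V(H)$ be the projection of $[Z_j]$, a motivated class. The other component of $[Z_j]$ is the restriction of $M^{-1}(T_jh)$. Writing $T_j = (T_j)_{\prim} + Ly_j$, we have $M^{-1}(T_jh) = (T_j)_{\prim}/e + y_jh$. The self-intersection of $Z_j$ on $H$ is $(-1)^ma_j$. Therefore
\[
(-1)^m(z_j,z_l) = a_j\delta_{jl} - Q(T_j,T_l)/e.
\]

Write $H^n(\tilde H) = H^n(H) \oplus \calE$, with $\calE$ the exceptional part. Let $\xi$ be the tautological class on $E$. By the blowup formula, $H^n(\tilde X)$ is the sum of $H^n(X)$ and the Gysin images of $\xi^i H^{n-2-2i}(Z)$ for $0 \leq i \leq m-1$. The terms with $i<m-1$ restrict onto $\calE$. By the key formula for a blowup, the class $\xi^{m-1}1_{Z_j}$ restricts to $[Z_j]$ modulo $\calE$. Hence the image of $H^n(\tilde X)$ is
\[
H^n(X) \oplus \calE \oplus \langle z_1, \dots, z_r\rangle.
\]
Let $\varphi_j$ be a fibre of $E \to Z$ over $Z_j$, and let $w_j$ be the restriction of $-\tilde M^{-1}\varphi_j$ to $\tilde H$. Intersecting $\varphi_j$ with the classes just listed shows that $w_j$ is orthogonal to $H^n(X) \oplus \calE$ and that $(w_j,z_l) = \delta_{jl}$. So the $w_j$ form the dual basis of $\langle z_1, \dots, z_r \rangle$. As they are motivated, the matrix $((z_j,z_l))$ is invertible over $R$, and $\Delta \in R^\times$. Moreover $V(\tilde H)$ is the orthogonal complement of the $z_j$ in $V(H)$. Its dimension $N-r$ is positive and even.

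Choose $\tilde H$ and $\theta$ by Lemma~\ref{pfaff}, and put
\[
\zeta = Z_1 \wedge \cdots \wedge Z_r \wedge \theta^{\wedge (N-r)/2}, \qquad
\omega = z_1 \wedge \cdots \wedge z_r \wedge \theta^{\wedge (N-r)/2}.
\]
Then $\zeta$ is algebraic on $H^N$, and $\omega$ is its projection to $\wedge^N V(H)$. The number $(-1)^{mN}(\omega,\omega)$ is a positive rational multiple of $\Delta$. Apply Proposition~\ref{transport} to a pencil through $H$. Since $r<N$, the algebraic class $f = i_*\zeta$ equals $i_*\omega$. It is therefore simple, with $Q_1(f) = (-1)^{mN}(\omega,\omega)/\kappa$. This proves (b).

Now repeat the construction, for the same $M$, with the empty list if $N$ is even and with the list $T_0$ if $N$ is odd. We obtain a smooth $H_0 \in |M|$ and a class $\omega_0 \in \wedge^N V(H_0)$ of nonzero rational self-intersection. It is algebraic, because $M^{-1}(T_0h)$ is a rational multiple of $L^{m-1}h$. Join $H_0$ and $H$ by pencils to a general member of $|M|$. Two applications of Proposition~\ref{transport}(b) show that the parallel transport $\omega_0' \in \wedge^N V(H)$ of $\omega_0$ is motivated. So
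\[
u = (\omega_0', \omega) = (\omega_0', \zeta)
\]
belongs to $R$. Since $\wedge^N V(H)$ is a line, $u^2 = (\omega_0',\omega_0')(\omega,\omega) \in \QQ^\times\Delta$. Thus $u$ is a unit and $\Delta \in D$. Finally, algebraic classes are $\ell$-integral for almost all $\ell$, and parallel transport preserves integrality. So $u$ and $\Delta$ are $\ell$-integral for almost all $\ell$.
\end{proof}

\begin{cor} \label{cone}
The ring $R$ is contained in the finite ad\`eles of $\QQ$. Each of its elements is a rational number plus a positive rational combination of numbers $Q_1(f)$.
\end{cor}
\begin{proof}
Let $R_+$ be the set of elements of the stated form. By Lemma~\ref{smooth} and the case $r=1$ of Proposition~\ref{gram}, every $Q(z)$ is ad\`elic and has the form $a - cQ_1(f)$ with $a,c$ rational and $c>0$. In particular $-Q(z) \in R_+$ for all $z$. By Lemma~\ref{orth} this gives $-Q_1(f) \in R_+$ for all $f$, so $Q(z) \in R_+$ as well. Now use Lemma~\ref{span}.
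\end{proof}

\begin{prop} \label{open}
Let $S$ be a symmetric matrix over $R$. There is a nonempty open set of real symmetric matrices such that $\det(\Gamma - S) \in D$ for every rational $\Gamma$ in this set.
\end{prop}
\begin{proof}
The matrix $S$ is an $R$-linear combination of matrices $bb^T$, with $b$ a rational column vector. By Corollary~\ref{cone}, there is thus a rational matrix $S_0$ such that $S-S_0$ is a positive rational combination of matrices $Q_1(f)bb^T$. Apply Lemma~\ref{orth} to the classes $f$, each listed four times. A positive definite quaternary form over $\QQ$ represents every positive rational number. So we obtain cycles $y_i$ on one variety $Y$ with $S-S_0 = (Q(y_i,y_j))$.

Choose rational vectors $c_1, \dots, c_t$ such that the $c_jc_j^T$ form a basis of the symmetric matrices. After rescaling the $c_j$, Lemma~\ref{smooth} gives smooth connected $T_j \subset Y$ having the same primitive part as $\sum_i (c_j)_i y_i$. Apply Proposition~\ref{gram} to the list in which $T_j$ occurs $n_j>0$ times. By Sylvester's determinant identity,
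\[
\Delta = \prod_j a_j^{n_j} \cdot \det\bigl(1 - B(S-S_0)\bigr), \qquad B = \sum_j \frac{n_j}{ea_j}\, c_jc_j^T.
\]
The $a_j$ do not depend on $e$ or the $n_j$, and the $n_j/e$ may be any positive rational numbers with sum less than $1$. So $B$ runs over the rational points of an open set of positive definite matrices. Take $\Gamma = B^{-1}+S_0$.
\end{proof}

\section{Motivated numbers}

By Corollary~\ref{cone}, the units of $R$ are finite id\`eles. We show that they are invisible to the real cyclic extensions of $\QQ$ of $2$-power degree.

\begin{lemma} \label{norm}
Let $E$ be a totally real number field. Every $u \in R^\times$ is the product of an element of $D$ and the norm of a finite id\`ele of $E$.
\end{lemma}
\begin{proof}
Put $d = [E:\QQ]$ and $y = (1,u,\dots,u^d)^T$. Apply Proposition~\ref{open} to $S = u^{-1}yy^T$. For $\Gamma$ invertible,
\[
\det(\Gamma-S) = \det(\Gamma)\, u^{-1} P_\Gamma(u), \qquad P_\Gamma(t) = t - \sum_{i,j=0}^d (\Gamma^{-1})_{ij}\, t^{i+j}.
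\]
The map $\Gamma^{-1} \mapsto P_\Gamma$ is an affine surjection, defined over $\QQ$, onto the polynomials of degree at most $2d$. So $P_\Gamma$ runs over all rational points of a nonempty open set of such polynomials.

Every real polynomial of degree at most $2d$ is a product of $d$ real polynomials of degree at most $2$, and $E$ is dense in $E \otimes \RR = \RR^d$. Hence norms of polynomials $w \in E[t]$ of degree at most $2$ are dense, and we may choose $\Gamma$ so that $P_\Gamma$ is the norm of some $w$. Then the ad\`ele $w(u)$ has norm $P_\Gamma(u) \in uD$, so it is an id\`ele.
\end{proof}

\begin{theorem} \label{rational}
We have $R = \QQ$.
\end{theorem}
\begin{proof}
Let $\chi$ be an even Dirichlet character of $2$-power order, viewed as a character of the finite id\`eles trivial on $\QQ^\times$. We show that $\chi$ kills $R^\times$, by induction on its order. If $\chi \neq 1$, the induction hypothesis applies to $\chi^2$, so $\chi$ kills $D$. The cyclic field $E$ cut out by $\chi$ is totally real, and $\chi$ kills norms from $E$. The induction step now follows from Lemma~\ref{norm}.

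Write $u \in R^\times$ as a positive rational number times $w \in \hat\ZZ^\times$. We have shown that the projection of $w$ to the Sylow pro-$2$ subgroup of $\hat\ZZ^\times$ is $\pm 1$. Since $\ZZ_2^\times$ is a pro-$2$ group, the $2$-adic component $u_2$ is rational and $u/u_2 \in \hat\ZZ^\times$.

Let $x \in R$. By Proposition~\ref{open}, $a-x$ is a unit for all rational $a$ in some interval. So $x_2$ is rational, and we may subtract it and assume $x_2=0$. Then $1-x/a \in \hat\ZZ^\times$ for all nonzero rational $a$ in an interval. Taking $a$ to be $v$-adically small gives $x_v=0$, for every $v$.
\end{proof}

\section{Invariant Tate classes} \label{sec:tate}

From now on $X$ is a smooth geometrically connected variety over $\FF_q$, of positive dimension and not necessarily proper. Let $A \to X$ be a principally polarized ordinary abelian scheme with a full level structure, of level at least $3$ and prime to $p$. Fix $\ell$, and assume that the Zariski closure $G_\ell$ of the monodromy on $H^1(A,\QQ_\ell)$ is connected. It is reductive, by the theorem of Zarhin and Mori.

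By Bertini's theorem, after enlarging $\FF_q$ there is a smooth curve $C^\circ \to X$ with the same geometric monodromy group and with a rational point $x$. Fix an embedding $W(k) \to \CC$. The canonical lift $\tilde A_x$ has complex multiplication, and its Hodge cocharacter is the slope cocharacter of Frobenius \cite{D1}. Its Mumford--Tate group is therefore the identity component of the Zariski closure of the powers of Frobenius. So for every $v$, the Hodge classes on a power $\tilde A_x^s$ are a $\QQ$-structure on the Tate classes of $A_x^s$, that is, the classes fixed by a power of $F$.

By \cite[Theorem~1.1]{O}, every rational Hodge class on a complex CM abelian variety is algebraic. The Hodge classes on $\tilde A_x^s$ thus specialize to algebraic classes on $A_x^s$, with which we identify them.

\begin{lemma} \label{hodge}
Every motivated class on $A_x^s$ is a Hodge class.
\end{lemma}
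\begin{proof}
It is a Tate class for each $v$. Its intersection numbers with Hodge classes lie in $R$, so are rational and independent of $v$ by Theorem~\ref{rational}. The intersection pairing between Hodge classes of complementary degrees is perfect.
\end{proof}

The crystalline cohomology of $A^s$ is an overconvergent $F$-isocrystal on $X$ \cite{Et}. Let $I$ be the set of Hodge classes, on all powers $A_x^s$, which are invariant under $G_\ell$ and whose crystalline component extends to a horizontal section over $X_k$.

\begin{prop} \label{invariants}
The $G_\ell$-invariants in $H^{2r}(A_x^s,\QQ_\ell(r))$ are spanned by elements of $I$.
\end{prop}
\begin{proof}
Let $C$ be the smooth completion of $C^\circ_k$. Because of the level structure, $A^s$ has semiabelian reduction on $C$. By K\"unnemann \cite{Ku}, it extends to a smooth projective variety $g: U \to C$, say of dimension $n+1$. Let $L$ be ample on $U$, and let $i$ be the inclusion of $A_x^s$.

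We first check that if $\xi$ is motivated on $U$, then $i^*\xi \in I$. It is a Hodge class by Lemma~\ref{hodge}. It is invariant under geometric monodromy and a power of $F$, hence under $G_\ell$. Its crystalline component extends to a Frobenius-equivariant horizontal section of the convergent isocrystal on $C^\circ_k$. This section is overconvergent by the full faithfulness theorem (see \cite{dJ, K1} for semistable crystals and \cite{K2} in general). The $\ell$-adic geometric invariants over $X$ and over $C^\circ$ coincide. By Lemma~\ref{compat} so do the overconvergent ones, and the section extends to $X_k$.

Now let $t$ be an invariant $\ell$-adic class. Using the Lefschetz decomposition, we may assume $t$ is primitive, with $j = n-2r \geq 0$. Write $Rg_*\QQ_\ell[n+1] \cong \bigoplus P^a[-a]$, with $P^a$ perverse. Then
\begin{align*}
H^{2r}(U) &= H^{-1}(P^{-j}) \oplus H^0(P^{-j-1}) \oplus H^1(P^{-j-2}), \\
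H^{2n+2-2r}(U) &= H^{-1}(P^{j+2}) \oplus H^0(P^{j+1}) \oplus H^1(P^{j}).
\end{align*}
In each line the first summand is the space of geometric invariants, and the other two restrict to zero at $x$. In the second line the last summand is the image of $i_*$.

Lift $t$ to $\xi \in H^{2r}(U)$. As $t$ is primitive, the first component of $L^{j+1}\xi$ vanishes. By relative hard Lefschetz \cite[5.4.10]{BBD}, we can alter $\xi$ by an element of $H^0(P^{-j-1})$ to make the second vanish too. Thus
\[
t = i^* L^{-j-1} i_* t_1
\]
for some $t_1 \in H^{2n-2r}(A_x^s)$. This operator commutes with $F$, which is semisimple on $H^*(A_x^s)$. So we may take $t_1$ to be a Tate class, and hence a $\QQ_\ell$-combination of algebraic classes. Then $t$ is a $\QQ_\ell$-combination of restrictions of motivated classes on $U$.
\end{proof}

Let $G \subseteq \mathrm{GSp}(H^1(\tilde A_x,\QQ))$ be the $\QQ$-subgroup fixing $I$, with classes of degree $2r$ twisted by the $r$-th power of the multiplier. The group $G_\ell$ is reductive and contains the homotheties, so it is the stabilizer of its invariants in these spaces. Proposition~\ref{invariants} therefore gives
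\begin{equation} \label{eq:form}
G \otimes \QQ_\ell = G_\ell.
\end{equation}

\section{The Mumford--Tate conjecture}

We state Jiang's conjecture in the form given in \cite[Conjecture~1.3]{BJ}.

\begin{conj} \label{conj}
Let $A$ be an ordinary abelian variety over a finitely generated field $K$ of characteristic $p$. Let $\tilde A$ be the canonical lift of $A_{\bar K}$ to $W(\bar K)$, viewed over $\CC$ by means of an embedding. Then the identity component of the $\ell$-adic monodromy group of $A$ is $\MT(\tilde A) \otimes \QQ_\ell$.
\end{conj}

It remains to carry the classes in $I$ from $\tilde A_x$ to $\tilde A$. The use of formal subtori for this purpose follows Noot \cite{N}, Chai \cite{C} and Jiang \cite{J1}.

Let $\calM$ be the Siegel moduli scheme over $W(k)$. Its completion at $x$ is a formal torus with Serre--Tate coordinates $q_{ij} = q_{ji}$, whose origin is $\tilde A_x$. By \cite[\S 4]{Ka}, $H^1_{\mathrm{dR}}$ has a basis $a_i, b_i$ over this torus such that the $b_i$ span $\Fil^1$ and
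\[
\nabla a_i = 0, \qquad \nabla b_i = \sum_j d\log q_{ij} \otimes a_j.
\]
At the origin, Frobenius fixes $a_i$ and multiplies $b_i$ by $p$. Moreover the Frobenius isogeny lifts, over the map $\Phi$ given by $q_{ij} \mapsto q_{ij}^p$ and the Frobenius of $W(k)$.

\begin{lemma} \label{torus}
There is a formal subtorus $\calT$ such that the completion of $X_k$ at $x$ maps into $\calT$, and along which every $t \in I$ of degree $2r$ extends to a horizontal section of $\Fil^r$.
\end{lemma}
\begin{proof}
For a symmetric matrix $y$, let $\nu(y)$ be the operator $a_i \mapsto 0$, $b_i \mapsto \sum_j y_{ij}a_j$, extended as a derivation to the cohomology of all powers. Since Frobenius multiplies $t$ by $p^r$, its expression in our basis has coefficients in $\QQ_p$ and is homogeneous of degree $r$ in the $b_i$. Its horizontal continuation is $\exp(-\nu(\log q))t$. Let $\calT$ be the subtorus whose cocharacters are the $y$ over $\ZZ_p$ with $\nu(y)t=0$ for all $t \in I$. Along $\calT$ the continuation is $t$ itself, which lies in $\Fil^r$.

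Let $k[[u]]$ be the completed local ring of $X_k$ at $x$, and lift the images of the $q_{ij}$ to $\tilde q_{ij} \in 1+(u)W(k)[[u]]$. As $t$ extends over $X_k$, the section $\exp(-\nu(\log\tilde q))t$ has coefficients in $W(k)[[u]][1/p]$. So does its part of degree $r-1$ in the $b_i$, namely $-\nu(\log\tilde q)t$. A character $\lambda$ trivial on $\calT$ is, as a linear form in $y$, a $\QQ_p$-combination of coefficients of the $\nu(y)t$. Hence $p^c\log\tilde q^\lambda \in pW(k)[[u]]$ for some $c$. Exponentiating shows that $(\tilde q^\lambda)^{p^c} \equiv 1$ modulo $p$, so that $q^\lambda = 1$ in $k[[u]]$.
\end{proof}

\begin{theorem} \label{main}
Conjecture~\ref{conj} holds whenever $p$ is odd.
\end{theorem}
\begin{proof}
The statement is unaffected by isogenies and by finite extensions of $K$. The case of a finite field was recalled in Section~\ref{sec:tate}. So we may assume that $A$ is the generic fibre of an abelian scheme as in that section.

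One inclusion is known (see \cite{BJ}). Indeed, automorphisms of $\bar K$ over $K$ act on $W(\bar K)$ and preserve $\tilde A$, so they preserve its Hodge classes, which are absolute \cite{D3}. A compact group acting on a rational space of such classes has countable, hence finite, image. Thus $G_\ell \subseteq \MT(\tilde A) \otimes \QQ_\ell$. Both groups being connected, by \eqref{eq:form} it suffices to show that $\MT(\tilde A)$ embeds in $G$.

Choose finitely many elements of $I$ which cut out $G$. By \cite{CDK}, the germ at $\tilde A_x$ of the locus where they remain Hodge classes lies in a closed algebraic subset $Z \subseteq \calM_\CC$, at each point of which some flat continuation of them is Hodge. At each point of $Z$ the Mumford--Tate group embeds in $G$. We show that $\tilde A$ is a point of $Z$.

Let $\calO$ be the coordinate ring of $\calT$, a power series ring over $W(k)$. Let $Z'$ be the Zariski closure of the image of $\Spec\calO[1/p]$ in the generic fibre of $\calM$. Since $\calO[1/p]$ embeds in its completion at the origin, $Z'_\CC$ is the Zariski closure of the formal germ of $\calT$ at $\tilde A_x$, extended to $\CC$. This germ is reduced, and by Lemma~\ref{torus} our classes stay in the Hodge filtration along it. Hence $Z'_\CC \subseteq Z$.

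Finally, embed $\bar K$ in an algebraic closure $\Omega$ of the fraction field of $k[[u]]$, over the function field of $X_k$. By Lemma~\ref{torus}, $A_\Omega$ is classified by a map $\calO \to \Omega$. As $\Phi$ preserves $\calT$, this map lifts to a Frobenius-equivariant map $\calO \to W(\Omega)$. The Frobenius isogeny lifts to the resulting abelian scheme over $W(\Omega)$, which is therefore the canonical lift. So $\tilde A$ is a point of $Z'$, and hence of $Z$.
\end{proof}

\section{Applications}

The conjecture of \cite{J2} also has a crystalline part, which follows from the same argument.

\begin{cor}
In the setting of Section~\ref{sec:tate}, the identity component of the monodromy group of the overconvergent $F$-isocrystal of $A$ at $x$ is the stabilizer of the crystalline components of $I$. It is a form of $\MT(\tilde A)$.
\end{cor}
\begin{proof}
The proof of Theorem~\ref{main} shows that $G \cong \MT(\tilde A)$, and the comparison of Betti and de~Rham cohomology shows that the stabilizer is a form of $G$. It contains the connected monodromy group by the definition of $I$. The latter has the same dimension as $G_\ell$ by \cite[Theorem~1.2.1]{DA}.
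\end{proof}

Jiang \cite{J2} proved that the Mumford--Tate conjecture for an ordinary family is equivalent to the first statement below and implies the second. Both now hold for all odd $p$.

\begin{cor}[Log Ax--Lindemann]
Let $f$ be a map from a smooth connected $k$-variety $X$ to the ordinary locus of $\calM_k$, and let $x \in X(k)$. The smallest formal subtorus containing the image of the completion of $X$ at $x$ is a component of the germ at $f(x)$ of the reduction of a special subvariety.
\end{cor}

\begin{cor}
The Hodge conjecture for complex abelian varieties of dimension $g$ implies the Tate conjecture for ordinary abelian varieties of dimension $g$ over finitely generated fields of odd characteristic.
\end{cor}

\begin{thebibliography}{99}

\bibitem{Ab} T. Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \emph{J. Amer. Math. Soc.} 31 (2018).

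\bibitem{AC} T. Abe and D. Caro, Theory of weights in $p$-adic cohomology, \emph{Amer. J. Math.} 140 (2018).

\bibitem{Anc} G. Ancona, Standard conjectures for abelian fourfolds, \emph{Invent. Math.} 223 (2021).

\bibitem{A1} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, \emph{Publ. Math. IH\'ES} 83 (1996).

\bibitem{A2} Y. Andr\'e, D\'eformation et sp\'ecialisation de cycles motiv\'es, \emph{J. Inst. Math. Jussieu} 5 (2006).

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).

\bibitem{BJ} M. Broe and R. Jiang, The Tate conjecture for abelian fourfolds, arXiv:2611.30237.

\bibitem{CDK} E. Cattani, P. Deligne and A. Kaplan, On the locus of Hodge classes, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{C} C.-L. Chai, Families of ordinary abelian varieties: canonical coordinates, $p$-adic monodromy, Tate-linear subvarieties and Hecke orbits, preprint, 2003.

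\bibitem{DA} M. D'Addezio, The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals, \emph{Selecta Math.} 26 (2020).

\bibitem{dJ} A. J. de Jong, Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic, \emph{Invent. Math.} 134 (1998).

\bibitem{D1} P. Deligne, Vari\'et\'es ab\'eliennes ordinaires sur un corps fini, \emph{Invent. Math.} 8 (1969).

\bibitem{D2} P. Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980).

\bibitem{D3} P. Deligne, Hodge cycles on abelian varieties, in Lecture Notes in Math. 900 (1982).

\bibitem{D4} P. Deligne, D\'ecompositions dans la cat\'egorie d\'eriv\'ee, in \emph{Motives}, Proc. Sympos. Pure Math. 55 (1994).

\bibitem{SGA} P. Deligne and N. Katz, \emph{SGA 7 II}, Lecture Notes in Math. 340 (1973).

\bibitem{Et} J.-Y. \'Etesse, Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens, \emph{Ann. Sci. \'Ec. Norm. Sup.} 35 (2002).

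\bibitem{G} O. Gabber, Sur la torsion dans la cohomologie $l$-adique d'une vari\'et\'e, \emph{C. R. Acad. Sci. Paris} 297 (1983).

\bibitem{J1} R. Jiang, $p$-adic monodromy and mod $p$ unlikely intersections, I, preprint, 2023.

\bibitem{J2} R. Jiang, $p$-adic monodromy and mod $p$ unlikely intersections, II, arXiv:2512.00687.

\bibitem{Ka} N. Katz, Serre--Tate local moduli, in Lecture Notes in Math. 868 (1981).

\bibitem{KM} N. Katz and W. Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, \emph{Invent. Math.} 23 (1974).

\bibitem{K1} K. S. Kedlaya, Descent of morphisms of overconvergent $F$-crystals, preprint, 2001.

\bibitem{K2} K. S. Kedlaya, Full faithfulness for overconvergent $F$-isocrystals, in \emph{Geometric Aspects of Dwork Theory}, de Gruyter (2004).

\bibitem{Kl} S. Kleiman, Geometry on Grassmannians and applications to splitting bundles and smoothing cycles, \emph{Publ. Math. IH\'ES} 36 (1969).

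\bibitem{Ku} K. K\"unnemann, Projective regular models for abelian varieties, semistable reduction, and the height pairing, \emph{Duke Math. J.} 95 (1998).

\bibitem{Mi} J. S. Milne, On the Hodge, Tate, and standard conjectures for abelian varieties, arXiv:2612.32557.

\bibitem{N} R. Noot, Models of Shimura varieties in mixed characteristic, \emph{J. Algebraic Geom.} 5 (1996).

\bibitem{O} OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, 2026, github.com/openai/math.

\bibitem{T} J. Tate, On the conjectures of Birch and Swinnerton-Dyer and a geometric analog, \emph{S\'eminaire Bourbaki} 306 (1966).

\end{thebibliography}

\end{document}
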